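# The order of the Shafarevich-Tate group modulo squares for arbitrary polarizations

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $(A,\lambda)$ be a polarized abelian variety over a global field $k$. When $\lambda$ is principal, Poonen and Stoll showed that the order of $\mathrm{III}(A)$, if finite, is a square or twice a square, and for Jacobians they separated the two cases by counting deficient places. For other polarizations an odd prime $p$ may divide the order to an odd power.

We define $p$-deficient places for an arbitrary polarization, and prove that their number has the parity of the exponent of $p$ in

$$\#\mathrm{III}(A)\cdot[A^\vee(k):\lambda A(k)]\,/\,\#A(k)[\lambda].$$

Over function fields this holds for every odd $p$ other than the characteristic. Over number fields it holds for unramified primes $p$ of good reduction above an explicit bound. The theorem is proved in a form that does not assume the finiteness of $\mathrm{III}(A)$.

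## 1. Introduction

Let $A$ be an abelian variety over a global field $k$, and suppose for the moment that $\mathrm{III}(A)$ is finite. A principal polarization turns the Cassels-Tate pairing into an antisymmetric self-duality of $\mathrm{III}(A)$ [Fl]. Poonen and Stoll [PS] showed that the order is then a square or twice a square, and that for a Jacobian the second case occurs exactly when the curve has an odd number of deficient places. Morgan [Mo] found a local formula for the variation of this dichotomy under quadratic twists. Morgan and Smith [MS] extended the pairing to finite Galois modules.

Without a principal polarization, odd primes can occur to an odd power. Stein [St], Keil [Ke] and Konstantinou [Ko] gave examples, using isogenies that relate $A$ to principally polarized varieties. Such isogenies need not exist, and we know of no published analogue of the count of deficient places in general.

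We give such an analogue at odd primes. To a polarization $\lambda$, an odd prime $p$ and a place $v$ we attach a sign depending only on $(A,\lambda)$ over $k_v$. If $N_p$ is the number of places where this sign is $-1$, then Theorem 7 says that

$$\operatorname{ord}_p\frac{\#\mathrm{III}(A)\cdot[A^\vee(k):\lambda A(k)]}{\#A(k)[\lambda]}\equiv N_p\pmod 2 .$$

Over a function field we need only $p\ne\operatorname{char}k$. Over a number field it is enough that $p$ be unramified in $k$, that $A$ have good reduction above $p$, and that $p>\max(4\dim A+1,[k:\mathbf Q])$. If $k$ is totally real or CM and $\lambda$ has type $(1,\dots,1,D)$, the inequality may be replaced by $p\ge7$. We prove nothing new at $p=2$, and we have not removed the restrictions over number fields.

The proof reduces the formula to a statement about the parity of the Selmer group of the finite symplectic module $\ker\lambda$. Sawin and Wood [SW] proved a topological analogue of that statement. For $p$-adic representations of rank two it is related to the parity theorems of [DD], [Ne1], [JN] and [BKNO].

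Sections 3 to 5 define the local signs, make the reduction, and settle the function field case. Over a number field we induce $\ker\lambda$ to a totally real field and lift its constituents to characteristic zero (Section 6). In Section 7 we use Taylor-Wiles primes [TW] to find a lift whose Selmer group vanishes. In Section 8 we show that such a lift has root number $+1$. The idea there, to deform a nontempered automorphic form, is due to Bellaïche and Chenevier [BC] and to Skinner and Urban [SU]; see also [Wa]. Section 9 completes the proof, Section 10 gives examples, and Section 11 states what remains open.

Section 8 uses Arthur's classification [Ar], whose remaining inputs are supplied by the preprints [AGIKMS] and [HD].

## 2. Notation

The prime $p$ is odd and differs from the characteristic of every local or global field considered. For an abelian group $M$, we write $M(p)$ for its $p$-primary torsion, $M_{\rm div}$ for its maximal divisible subgroup, and $M_{\rm nd}=M/M_{\rm div}$.

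Coefficients lie in a finite extension $E$ of $\mathbf Q_p$, with integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbf F$. We enlarge $E$ without comment, and fix $\overline E\cong\mathbf C$. The cyclotomic character is $\chi$, and its reduction is $\omega$. We write $M^\vee$ for a linear dual, $M^*=M^\vee\otimes\chi$, and $h^i=\dim H^i$.

A Galois module is *symplectic* if it has a perfect alternating pairing with multiplier $\chi$. A *Lagrangian* is a submodule equal to its orthogonal complement. Lifts of symplectic modules are always symplectic, and global lifts are unramified almost everywhere.

For a nonarchimedean local field $K$, let $I$ be the inertia group and $\Phi$ a geometric Frobenius. Characters of $G_K$ are viewed as characters of $K^\times$. For a lattice $T$, let $H^1_f(K,T)$ be the preimage of the Bloch-Kato subspace, and let $L_T$ be its image in $H^1(K,\overline T)$. Then $L_T$ and $L_{T^*}$ are orthogonal complements [BK]. Global groups $H^1_f$ have coefficients in $E$.

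"Weights" are Hodge-Tate weights, with $\chi$ of weight $1$. They are counted over all embeddings $K\to E$ unless one is specified. We use two facts about crystalline representations.

(C1) The difference $h^1_f-h^0$ is the number of positive weights [BK]. Hence $H^1_f=H^1$ if all weights are at least $2$.

(C2) For a representation over a complete local noetherian $\mathcal O$-algebra $B$, being crystalline with given weights is a Zariski closed condition on $\operatorname{Spec}B[1/p]$, including for Artinian points [Ki]. In particular it passes to limits.

Suppose that $B[1/p]$ is regular and that all fibres are crystalline with the same weights, none equal to $0$ or $1$. The spaces of crystalline cocycles then have constant dimension. By (C2), applied to the universal extension, they form a subbundle of the bundle of all cocycles.

## 3. Local signs

Let $K$ be a local field and $V$ a symplectic $\mathbf F[G_K]$-module. The cup product is a nondegenerate symmetric form on $H^1(K,V)$. For Lagrangians $L,L'$ of this form, put

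$$[L,L']=(-1)^{\dim L/(L\cap L')}.$$

This sign is $+1$ exactly when $L$ and $L'$ lie in the same one of the two families of Lagrangians.

We define a Lagrangian $L^0$ and a sign $\epsilon^0(V)$ in three cases.

1. If $K$ is archimedean, $L^0=0$ and $\epsilon^0(V)=(-1)^{\dim V/2}$.
2. If the residue characteristic is not $p$, $L^0$ is the unramified subspace and $\epsilon^0(V)=\epsilon_0(V)\det(-\Phi\mid V^I)^{-1}$. Here $\epsilon_0$ is Deligne's modular local constant [De, §6], for a self-dual measure.
3. If $K/\mathbf Q_p$ is unramified and $V$ is finite flat, $L^0$ is the flat subspace and $\epsilon^0(V)=1$.

The formula in case 2 makes sense for every module $X$, and $\epsilon^0(X)\epsilon^0(X^*)=\det X(-1)$. Indeed, $(X^*)^I$ is dual to $H^1(I,X)$, so both sides are multiplicative in exact sequences and compatible with reduction from characteristic zero, where the identity is standard. In particular $\epsilon^0(V)=\pm1$. This sign is independent of the additive character, and is $1$ for unramified $V$. Define

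$$\epsilon(V,L)=[L,L^0]\,\epsilon^0(V).$$

Now let $V$ be any symplectic module with a stable Lagrangian $X$, and let $\iota:H^1(K,X)\to H^1(K,V)$ be the natural map. Put

$$\mu(V,L,X)=(-1)^{\dim\iota^{-1}(L)-h^0(K,X)}\det X(-1).$$

The image of $\iota$ is Lagrangian, so

$$\mu(V,L,X)\,\mu(V,L',X)=[L,L'].\tag{1}$$

LEMMA 1. *In each of the three cases, $\mu(V,L,X)=\epsilon(V,L)$.*

*Proof.* By (1) we may take $L=L^0$. In case 1 both sides are $(-1)^{\dim X}$.

In case 3, $\iota^{-1}(L^0)$ is the flat subspace for $X$, by the uniqueness of flat models [Ra]. Its dimension is $h^0(K,X)+a$, where $a$ is the number of Fontaine-Laffaille weights of $X$ equal to $1$. Also $\det X(-1)=(-1)^a$.

In case 2, let $Q$ be the image of the connecting map $(X^*)^I\to H^1(I,X)$. This map is a $\Phi$-invariant bilinear form on $(X^*)^I$. It sends $(a,b)$ to the cocycle $t\mapsto\langle(t-1)\tilde a,\tilde b\rangle$, where tildes denote lifts to $V$. Expanding $\langle t\tilde a,t\tilde b\rangle=\langle\tilde a,\tilde b\rangle$ shows that the form is symmetric.

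Thus $\Phi$ acts orthogonally on $Q$, and

$$\epsilon^0(V)=\epsilon^0(X)\epsilon^0(X^*)\det(-\Phi\mid Q)=\det X(-1)\,(-1)^{\dim Q^\Phi}.$$

Finally, $\iota^{-1}(L^0)$ is an extension of $Q^\Phi$ by the unramified subspace for $X$, which has dimension $h^0(K,X)$. □

The next lemma is a form of a theorem of Nekovář [Ne2].

LEMMA 2. *In case 2, let $T$ be a symplectic lattice with $H^0(K,T)=0$. Then $\epsilon(\overline T,L_T)$ is the root number $w(T)$ of $T\otimes E$.*

*Proof.* Let $C=H^1(I,T)_{\rm tors}$. Then $\overline T^I$ is an extension of $C[\varpi]$ by $T^I/\varpi$, so $w(T)\epsilon^0(\overline T)=\det(-\Phi\mid C[\varpi])$.

Duality for $I$ gives a perfect $\Phi$-invariant form on $C$, which is symmetric by the calculation above. The determinant is therefore $(-1)^{\dim C_1/\varpi}$, where $C_1$ is the generalized $1$-eigenspace of $\Phi$.

Since $H^1(K,T)$ is finite, $L_T/(L_T\cap L^0)$ is the image of $C^\Phi$ in $C_1/\varpi$. This image has even codimension, because $((\Phi-\Phi^{-1})a,b)$ is a perfect alternating form on $C_1/C^\Phi$. □

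For a crystalline symplectic lattice $T$, let $\gamma(T)$ be $(-1)$ raised to the sum of its nonpositive weights. If $Y\subset T$ is a stable Lagrangian with weights $h$, then

$$\gamma(T)=(-1)^{\sum h+\#\{h>0\}}.\tag{2}$$

LEMMA 3. *Let $K/\mathbf Q_p$ be finite. Let $T$ be a crystalline symplectic lattice with no weight $0$ or $1$, and $Y\subset T$ a stable Lagrangian. Then $\mu(\overline T,L_T,\overline Y)=\gamma(T)$.*

*Proof.* We have $\det\overline Y(-1)=(-1)^{\sum h}$, and $\dim L_Y-h^0(K,\overline Y)=\#\{h>0\}$ by (C1). So we must show that $\iota^{-1}(L_T)/L_Y$ has even dimension. This space is dual to $C/\varpi$, where $C$ is the finite cokernel of $H^1_f(K,T)\to H^1_f(K,Y^*)$.

Lift a crystalline cocycle $a$ of $Y^*$ both to a crystalline cocycle $\tilde a$ of $T\otimes E$ and to a cochain $a'$ of $T$. Then $\tilde a-a'$ defines a class $\theta(a)\in H^1(K,Y\otimes E/\mathcal O)$. By local duality, the left kernel of the pairing $\operatorname{inv}(\theta(a)\cup b)$ on $H^1_f(K,Y^*)$ is the image of $H^1_f(K,T)$.

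Since $(\tilde a-a')\cup(\tilde b-b')=0$, we have

$$\tilde a\cup\tilde b\equiv\theta(a)\cup b+a\cup\theta(b)\pmod{\mathcal O}.$$

The left side has invariant zero, so the pairing is alternating. It is perfect on $C$, so $\dim C/\varpi$ is even. □

LEMMA 4. *Let $K/\mathbf Q_\ell$ be finite, and let $T,T'$ be lifts of $V$ without invariants. Suppose that they lie on one irreducible component of the generic fibre of the lifting ring if $\ell\ne p$, or of a crystalline lifting ring with no weight $0$ or $1$ if $\ell=p$. Then $[L_T,L_{T'}]=1$.*

*Proof.* Let $B$ be the domain defining the component. Represent the cohomology of the universal lift by a minimal free complex $P^0\to P^1\to P^2$. Local duality is a chain map $P\to P^\vee[-2]$, which we make symmetric by averaging. It is an isomorphism by minimality. So $P^1$ is a unimodular quadratic module lifting $H^1(K,V)$.

The open subset of $\operatorname{Spec}B[1/p]$ where $H^0$ vanishes is connected. Over it, the cocycles representing $H^1_f$ form a Lagrangian subbundle of $P^1$. For $\ell\ne p$ they are the coboundaries, and for $\ell=p$ we use Section 2 and the regularity of $B[1/p]$.

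This subbundle lies in one of the two components of the scheme of Lagrangians of $P^1$. At the points $T$ and $T'$, its saturations reduce to $L_T$ and $L_{T'}$. □

## 4. The parity of a symplectic module

Let $k$ be a global field and $V$ a symplectic $\mathbf F[G_k]$-module. Choose local Lagrangians $\mathcal L=(L_v)$, almost all unramified, and put

$$s(V,\mathcal L)=\dim\operatorname{Sel}(V,\mathcal L)-h^0(k,V).$$

By Poitou-Tate duality the global classes form a Lagrangian in the sum of the local groups. This gives the formula of Mazur and Rubin [MR]:

$$(-1)^{s(V,\mathcal L)+s(V,\mathcal L')}=\prod_v[L_v,L'_v].\tag{3}$$

If $k$ is a number field, assume in the rest of this section that $p$ is unramified in $k$ and that $V$ is finite flat above $p$. By (3),

$$\delta(V)=(-1)^{s(V,\mathcal L)}\prod_v\epsilon(V,L_v)$$

is independent of $\mathcal L$. It is multiplicative in orthogonal sums. It is unchanged by enlarging $\mathbf F$ or negating the pairing.

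LEMMA 5. (a) *If $X\subset V$ is stable and isotropic, then $\delta(V)=\delta(X^\perp/X)$.*

(b) *If $k/F$ is an extension of number fields, then $\delta(\operatorname{Ind}_k^FV)=\delta(V)$.*

*Proof.* (a) The sum of $V$ and $X^\perp/X$, the latter with its pairing negated, has a stable Lagrangian. So it suffices to show that $\delta(V)=1$ when $X$ is Lagrangian.

Give $X$ and $V/X=X^*$ the local conditions induced by $\mathcal L$; these are dual to each other. Morgan and Smith [MS, §1.2] construct a pairing on $\operatorname{Sel}(X^*)$ whose kernel is the image of $\operatorname{Sel}(V)$. Their duality and naturality identities show that it is $\mathbf F$-balanced and antisymmetric, so this image has even codimension.

The cohomology sequence and the Greenberg-Wiles formula now give

$$s(V,\mathcal L)\equiv s(X)-s(X^*)=\sum_v\left(\dim\iota^{-1}(L_v)-h^0(k_v,X)\right)\pmod2 .$$

Apply Lemma 1 and $\prod_v\det X_v(-1)=1$.

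(b) Shapiro's lemma preserves $s$ and the subspaces $L^0$. Put $\eta=\det\operatorname{Ind}_k^F1$. At a place $v$ of $F$, the sign $\epsilon^0(\operatorname{Ind}V)$ differs from the product of the signs above $v$ by $\eta_v(-1)^{\dim V/2}$. This is immediate in cases 1 and 3. In case 2 it follows from inductivity in degree zero [De], since the square of Langlands' constant is $\eta_v(-1)$. These factors have product $1$. □

For a number field $k$, let $k_0$ be its maximal totally real subfield and $\tilde k$ its Galois closure over $k_0$.

THEOREM 6. *We have $\delta(V)=1$ in each of the following cases.*

1. *$k$ is a function field.*
2. *$k$ is a number field, $p\nmid[\tilde k:k_0]$, and $p\ge2d+2$, where $d$ is the largest dimension of a composition factor of $V$.*

*Proof in case 1.* Let $C$ be the curve of $k$, and $j$ the inclusion of its generic point. For the unramified conditions, the Selmer group is $H^1(C,j_*V)$. Hence $s(V,\mathcal L)=\dim H^1(\overline C,j_*V)^\Phi$.

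Poincaré duality makes $\Phi$ orthogonal on $H^1(\overline C,j_*V)$, and makes $H^0$ dual to $H^2$. Therefore

$$(-1)^{s(V,\mathcal L)}=\det\left(-\Phi\mid R\Gamma(\overline C,j_*V)\right)^{-1}.$$

The right side is $\prod_v\epsilon^0(V_v)$, by Deligne's product formula for modular representations [De, §7]. □

Case 2 is proved in Sections 6 to 9.

## 5. The criterion for an arbitrary polarization

Let $(A,\lambda)$ be a polarized abelian variety, and put $M=A[\lambda](p)$. This group is an orthogonal sum of planes $(\mathbf Z/p^n)^2$ for the Weil pairing. It follows that

$$X=\sum_{i\ge1}\left(p^iM\cap M[p^i]\right)$$

is isotropic, and that $V=X^\perp/X$ is killed by $p$. Let $\phi:A\to A_0=A/X$ be the quotient map. Then $\lambda=\phi^\vee\lambda_0\phi$ for a polarization $\lambda_0$ with $A_0[\lambda_0](p)=V$.

Suppose that the base is a local field $K$. If its residue characteristic is $p$, assume that $K/\mathbf Q_p$ is unramified and that $A$ has good reduction. The image $L$ of $A_0^\vee(K)$ in $H^1(K,V)$ is Lagrangian by Tate duality. Put

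$$i_K(\phi)=\operatorname{ord}_p\frac{[A_0(K):\phi A(K)]}{\#A(K)[\phi]},\qquad w_p(A,\lambda/K)=\epsilon(V,L)\,(-1)^{i_K(\phi)}\det X^{\rm ss}(-1).$$

A place $v$ of a global field is *$p$-deficient* if $w_p(A,\lambda/k_v)=-1$. When $M$ is killed by $p$, the sign is just $\epsilon(M,L)$.

An archimedean place is $p$-deficient exactly when $\frac12\operatorname{ord}_p\deg\lambda$ is odd. A place of good reduction is never $p$-deficient. Indeed, there $L=L^0$, and the last two factors cancel by the dimension formulas in the proof of Lemma 1.

For an isogeny $\psi:A\to B$ over a global field $k$, put

$$i(\psi)=\operatorname{ord}_p\frac{[B(k):\psi A(k)]\cdot\#\mathrm{III}(A)_{\rm div}[\psi]}{\#A(k)[\psi]}.$$

This is additive under composition, since isogenies are surjective on $\mathrm{III}_{\rm div}$.

THEOREM 7. *Let $(A,\lambda)$ be a polarized abelian variety over a global field $k$, and let $p\ne\operatorname{char}k$ be an odd prime. If $k$ is a number field, assume that*

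1. *$p$ is unramified in $k$ and $A$ has good reduction above $p$;*
2. *$p\nmid[\tilde k:k_0]$;*
3. *$p\ge2d+2$, where $d$ is the largest dimension of a composition factor of $A[\lambda](p)$.*

*Let $N_p$ be the number of $p$-deficient places. Then*

$$\operatorname{ord}_p\#\mathrm{III}(A)_{\rm nd}(p)+i(\lambda)\equiv N_p\pmod2 .$$

Note that $d\le2\dim A$, and that $d\le2$ for type $(1,\dots,1,D)$.

*Proof.* Write $q(A,\lambda)$ for the left side. For every isogeny $\psi$ out of $A$, the Kummer sequence gives

$$\operatorname{ord}_p\frac{\#\operatorname{Sel}^\psi}{\#A(k)[\psi]}=i(\psi)+\operatorname{ord}_p\#\mathrm{III}(A)_{\rm nd}[\psi].\tag{4}$$

Apply this to $\phi$ and $\phi^\vee$. The kernel of $\phi^\vee$ on $\mathrm{III}_{\rm nd}$ is dual to the cokernel of $\phi$. The Greenberg-Wiles formula therefore yields

$$q(A,\lambda)\equiv q(A_0,\lambda_0)+\sum_vi_{k_v}(\phi)\pmod2 .$$

The pairing $\langle a,\lambda_0b\rangle$ is alternating on $\mathrm{III}(A_0)_{\rm nd}(p)$ by [PS, Cor. 6], and its kernel is the kernel of $\lambda_0$. So (4) gives $q(A_0,\lambda_0)\equiv s(V,\mathcal L)$ for the Kummer conditions $\mathcal L$. Now use Theorem 6 and $\prod_v\det X_v^{\rm ss}(-1)=1$. □

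## 6. Lifts over totally real fields

In Sections 6 to 8, $F$ is totally real and $V$ is a symplectic $\mathbf F[G_F]$-module of dimension $2n$. The prime $p$ may ramify in $F$. We assume:

(∗) $V$ is absolutely irreducible over $F(\zeta_p)$. Moreover $p\ge2d+2$, where $d$ bounds the dimensions of the constituents of $V$ under the subgroup generated by the pro-$p$ Sylow subgroups of $G_F$.

The image of $G_{F(\zeta_p)}$ is then adequate [BLGGT, Prop. 2.1.2]. In particular it has no quotient of order $p$, and its semisimple elements span $\operatorname{End}V$.

A crystalline lift at $v\mid p$ is *admissible* if its weights at each embedding are distinct and outside $[-1,2]$, and it preserves a full isotropic flag over some finite extension. A component of a crystalline lifting ring is *good* if it contains an admissible point. A global lift is *good* if it lies on good components above $p$. Goodness is preserved by finite extension, and implies potential diagonalizability [BLGGT, Lemma 1.4.3].

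PROPOSITION 8. *Let $S$ be a finite set of finite places containing those above $p$ and those ramified in $V$. For each $v\in S$, choose a component of the generic fibre of the local lifting ring, taking a good crystalline component if $v\mid p$. Let $R$ be the corresponding global deformation ring.*

(a) *$R$ is finite over $\mathcal O$, and $R[1/p]\ne0$.*

(b) *Every good lift $\rho$ becomes automorphic over a totally real Galois extension, which can be taken linearly disjoint from any given finite extension. It is pure at all finite places, and $H^1_f(F,\mathfrak{sp}(\rho))=0$.*

(c) *If one good lift of $V$ is automorphic, then all are.*

*Proof.* Choose a CM quadratic extension of $F$, split at $S$ and disjoint from $F(V,\zeta_p)$. Over it our lifts are polarized, totally odd, regular and potentially diagonalizable, and (∗) still holds.

These are the hypotheses of the automorphy lifting and potential automorphy theorems [BLGGT, Thms. 4.2.1, 4.5.1]. With solvable descent [BLGGT, Lemma 2.2.2], they give (c) and the first claim of (b). Purity follows from [Car]. The adjoint Selmer group of a potentially automorphic polarized representation with adequate residual image vanishes by [Al].

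For (a) we follow [KW]. Each chosen component maps into a component for $\mathrm{GL}_{2n}$. The polarized deformation ring for these components has a point by [BLGGT, Thm. 4.3.1], and that point is potentially automorphic. The ring is therefore finite over $\mathcal O$ by [BLGGT, Thm. 2.3.2 and Lemma 1.2.3]. By residual irreducibility $R$ is finite over it.

Finally, $V$ is odd and $H^0(F,\mathfrak{sp}(V)(1))=0$. So the standard presentation [BG, §4] has the form

$$R=\mathcal A/(f_1,\dots,f_r),\qquad\dim\mathcal A=r+1,\tag{5}$$

where $\mathcal A$ is a power series ring over the completed tensor product of the local rings. Thus $\dim R\ge1$. □

We will also use that lifts always exist locally away from $p$ [DHKM], and that pure local lifts are regular points of the generic fibres [BG].

For a pure lift $\rho$, crystalline above $p$, the global root number is

$$w(\rho)=(-1)^{n[F:\mathbf Q]}\prod_{v\mid p}\gamma(\rho_v)\prod_{v\nmid p\infty}w(\rho_v).\tag{6}$$

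The first two factors are the archimedean contribution: a pair of weights $h>0$ and $1-h$ contributes $(-1)^h$. Put $\Delta(\rho)=(-1)^{h^1_f(F,\rho)}w(\rho)$.

Flach's pairing [Fl] is alternating because $p$ is odd. Hence

$$h^1_f(F,\rho)\equiv s\bigl(V,(L_{\rho_v})\bigr)\pmod2.\tag{7}$$

For two such lifts, (3) and Lemma 2 give

$$\Delta(\rho)\Delta(\rho')=\prod_{v\mid p}[L_{\rho_v},L_{\rho'_v}]\,\gamma(\rho_v)\gamma(\rho'_v).\tag{8}$$

## 7. Lifts with trivial Selmer groups

Fix good components above $p$, and a CM quadratic extension $F^c/F$ disjoint from $F(V,\zeta_p)$. An *auxiliary set* is a set

$$\Xi=\{1,\chi,\rho_1,\dots,\rho_J\},$$

where each $\rho_j$ is induced from an algebraic character $\Psi_j$ of $F^c$, has determinant $\chi$, and is crystalline above $p$. We impose two conditions.

1. At each embedding, the weights of the $\rho_j$ differ by at least $2$ from those of the fixed components.
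2. For each $j$ there is a place $\mathfrak l_j\nmid p$, split in $F^c$, at which $V$ and the other $\rho_i$ are unramified and $\overline\Psi_j$ has order at least $3$ on inertia.

PROPOSITION 9. *Let $\mathcal X$ be the set of lifts $\rho$ on the fixed components that have $h^1_f(F,\rho)$ even and are unramified at every place $v\nmid p$ where some $\rho_j$ ramifies. If $\mathcal X$ is nonempty, it contains a lift with*

$$H^1_f(F,\rho\otimes\xi^\vee)=0\quad\text{for all }\xi\in\Xi .$$

*Proof.* Choose $\rho\in\mathcal X$ minimizing $\sum_\xi h^1_f(F,\rho\otimes\xi^\vee)$. Suppose that some $W=\rho\otimes\xi^\vee$ has nonzero Selmer group.

Let $S$ contain the places above $p$ and those where $\rho$ or a $\rho_j$ ramifies, and put $\mathfrak g=\mathfrak{sp}(\rho)$. By purity, $H^1=H^1_f$ away from $p$ for both $W$ and $\mathfrak g$. No weight of $W$ is $0$ or $1$.

If $\xi=1$, then $W^*=W$, and we choose Selmer cocycles $x,y$ with independent classes. Otherwise half the weights of $W$ are positive and complex conjugations have trace zero. So $h^1_f(F,W)=h^1_f(F,W^*)$, and we choose nontrivial Selmer cocycles $x$ for $W$ and $y$ for $W^*$.

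*Step 1: a reciprocity law.* The action of $\mathfrak g$ on $W$ gives a pairing $W\times W^*\to\mathfrak g^*$. The class of $x\cup y$ is locally trivial, because a local invariant of $\mathfrak g$ preserves $H^1_f$, which is orthogonal to $y$. Since $H^1_f(F,\mathfrak g)=0$, Poitou-Tate duality gives a cochain $z$ on $G_{F,S}$ with $dz=x\cup y$.

Consider a first order deformation $((1+\varepsilon a)\rho,\ x+\varepsilon x_1)$ of $(\rho,x)$ on a group mapping to $G_{F,S}$. Then $dx_1=-a\cup x$, so

$$c=x_1\cup y-a\cup z$$

is a $2$-cocycle with values in $E(1)$.

Take the group to be $G_{F_v}$ with $v\in S$, and take the deformation to be crystalline if $v\mid p$. Then $\operatorname{inv}_vc$ is independent of $x_1$, since $y$ annihilates $H^1_f(F_v,W)$. It vanishes if $a=da_0$, since then we may take $x_1=-a_0x$, giving $c=-d(a_0\cup z)$. So it is a linear function of the class of $a$, defined on a subspace of $H^1_f(F_v,\mathfrak g)$.

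The vanishing of $H^1_f(F,\mathfrak g)$ also shows that $H^1(G_{F,S},\mathfrak g^*)$ surjects onto $\bigoplus_{v\in S}H^1_f(F_v,\mathfrak g)^\vee$. After adding a cocycle to $z$, we may therefore assume that

$$\operatorname{inv}_vc=0\quad\text{for all }v\in S\text{ and all such deformations.}\tag{9}$$

*Step 2: the choice of a Frobenius element.* Some $\sigma\in G_{F^c(\mu_{p^\infty})}$ has an eigenvalue $\alpha\ne\pm1$ on $V$. Otherwise all semisimple elements of the image would be involutions, hence self-adjoint, and they could not span $\operatorname{End}V$. Multiplying $\sigma$ by inertia elements at the $\mathfrak l_j$, we arrange that $\alpha^{\pm1}$ is not an eigenvalue of any $\bar\xi(\sigma)$.

Every lift of $V$ splits under $\sigma$ as $T_+\oplus T_0\oplus T_-$, where $T_\pm$ lifts the generalized $\alpha^{\pm1}$-eigenspace. Let $e\in\mathfrak g$ act on these summands by $1,0,-1$. Then $\sigma-1$ is invertible on $eW$. Put

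$$\Lambda(\sigma)=\langle(\sigma-1)^{-1}e\,x(\sigma),y(\sigma)\rangle-\langle e,z(\sigma)\rangle .$$

We claim that we can make $\Lambda(\sigma)\ne0$. Let $H$ be the common kernel of $\rho$ and the members of $\Xi$. The Lie algebra of $G_{F,S}/H$ is reductive. It acts semisimply on $W$ and $W^*$, without invariants. So the first cohomology of this group in $W$ and $W^*$ vanishes, and restriction to $H$ is injective on their Selmer groups.

Both representations are absolutely irreducible, by Mackey's criterion when $\xi=\rho_j$, and they are nonisomorphic unless $\xi=1$. It follows that $(x,y)(H)$ spans $W\oplus W^*$.

Multiplying $\sigma$ by a commutator $[g_1,g_2]$ in $H$ leaves $e$, $x(\sigma)$ and $y(\sigma)$ unchanged. It changes $\Lambda(\sigma)$ by

$$\pm\left(\langle ex(g_1),y(g_2)\rangle-\langle ex(g_2),y(g_1)\rangle\right).$$

This is not identically zero, which proves the claim.

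*Step 3: passage to a limit.* Choose places $q_m\notin S$ of norm $1$ modulo $p^m$, with Frobenius elements $\sigma_m$ tending to $\sigma$ in $G_{F,S}$. Let $F_1$ be the splitting field of $V$ and all $\bar\xi$. Let $\Gamma_m$ be the Galois group over $F$ of the maximal pro-$p$ extension of $F_1$ unramified outside $S\cup\{q_m\}$, and let $\tau_m$ generate inertia at $q_m$. Define $\Gamma_0$ likewise without $q_m$. The cochains $x,y,z$ factor through $\Gamma_0$.

These pro-$p$ groups have boundedly many generators. So the quotients of the $\Gamma_m$ by a fixed term of their Frattini series have bounded order. Pass to a subsequence along which all these quotients stabilize, together with the elements $\sigma_m,\tau_m$, the maps from the $G_{F_v}$ for $v\in S$, and the maps to the quotients of $\Gamma_0$.

The inverse limit $\Gamma_\infty$ is topologically finitely generated. It contains commuting elements $\sigma,\tau$, and its quotient by the closed normal subgroup generated by $\tau$ is $\Gamma_0$.

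Let $R_m$ classify deformations of $V$ to $\Gamma_m$ that lie on the components of $\rho$ at $S$, and on which $\tau_m$ acts as $(1+u,1,(1+u)^{-1})$ on $T_+\oplus T_0\oplus T_-$, with $(1+u)^{p^m}=1$. Define $R_\infty$ in the same way, with no condition on $u$.

The local ring at $q_m$ is formally smooth over $\mathcal O[u]/((1+u)^{p^m}-1)$, of relative dimension $\dim\mathfrak g$. As in (5),

$$R_m=\mathcal A/\left((1+u)^{p^m}-1,\ f_1^{(m)},\dots,f_r^{(m)}\right),\qquad\dim\mathcal A=r+2,$$

where $u$ is now one of the variables of $\mathcal A$. The number of variables is bounded. Passing to a subsequence, we may assume that $\mathcal A$ is fixed, that $f_i^{(m)}\to f_i$, and that $R_\infty=\mathcal A/(f_1,\dots,f_r)$.

By Proposition 8, $R_\infty/u$ is finite over $\mathcal O$, and its generic fibre has zero tangent space at $\rho$. So $R_\infty$ is finite over $\mathcal O[[u]]$, and its local ring at $\rho$ is a discrete valuation ring with uniformizer $u$. Let $Z$ be the normalization of the component of $\operatorname{Spec}R_\infty[1/p]$ through $\rho$.

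*Step 4: the class $x$ deforms along $Z$.* At a point $b\in Z$, consider the cocycles of $\Gamma_\infty$ in $\rho_b\otimes\xi^\vee$ that are crystalline above $p$ and whose value at $\tau$ has zero $T_0$-component. Let $h_\xi(b)$ be the dimension of this space modulo coboundaries.

By Section 2, the space is the kernel at $b$ of a map of vector bundles on $Z$. So $h_\xi$ is upper semicontinuous. At $b=\rho$ its cocycles vanish on $\tau$, since $\sigma-1$ kills their value there. Hence $h_\xi(\rho)=h^1_f(F,\rho\otimes\xi^\vee)$.

Infinitely many points of $Z$ have $1+u$ equal to a $p$-power root of unity. Choose one, $b$, at which every $h_\xi$ takes its generic value, $\mathcal A[1/p]$ is regular, and $R_\infty$ is étale over $\mathcal O[[u]]$. Then $f_1,\dots,f_r,u-u(b)$ are local coordinates at $b$. The implicit function theorem gives points $\rho^{(m)}$ of $R_m$ converging to $b$.

These are good lifts over $F$. Their local condition at $q_m$ is the unramified one, because $\overline T_\pm$ have no cohomology there and $T_0$ is unramified. So they lie in $\mathcal X$, by (3), (7) and Lemma 4.

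Choose bases of their lattices of Selmer cocycles that are independent modulo $\varpi$, and pass to a convergent subsequence. By (C2), we get $h_\xi(b)\ge h^1_f(F,\rho^{(m)}\otimes\xi^\vee)$ along this subsequence, for every $\xi\in\Xi$. The minimality of $\rho$ forces $h_\xi(b)=h_\xi(\rho)$ for every $\xi$. The kernels therefore form bundles near $\rho$, and $x$ extends to a local section.

*Step 5: the contradiction.* Reduce this section modulo $u^2$. We obtain a pair $(a,x_1)$ on $\Gamma_\infty$, crystalline above $p$, with $a(\tau)=e$. The relation $\sigma\tau=\tau\sigma$ gives $x_1(\tau)=(\sigma-1)^{-1}e\,x(\sigma)$. Hence the cocycle $c$ of Step 1 satisfies

$$c(\tau,\sigma)-c(\sigma,\tau)=\Lambda(\sigma)\ne0 .$$

Scale $c$ to be integral. For each $j$, its reduction modulo $p^j$ is a cocycle of $\Gamma_m$ for all large $m$. Its invariants at $S$ vanish by (9). Its invariant at $q_m$ is a unit times $c(\tau,\sigma)-c(\sigma,\tau)$, by the formula for the tame symbol. For large $j$ this contradicts global reciprocity. □

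## 8. The root number of such a lift

We first need a local lemma. Write $\mathrm{St}$ for the two-dimensional Steinberg parameter.

LEMMA 10. *Let $K/\mathbf Q_\ell$ be finite. Let $\Pi$ be an irreducible representation of the split group $\mathrm{SO}_{2N+1}(K)$ with Langlands parameter $\varphi\oplus|\cdot|^{1/2}\oplus|\cdot|^{-1/2}$, where $\varphi$ is tempered. Let $\nu$ be the monodromy operator of $\varphi\oplus\mathrm{St}$, and let $U$ be a compact open subgroup with $\Pi^U\ne0$.*

*Then some Hecke operator of level $U$ is the identity on $\Pi^U$ and kills every tempered representation whose monodromy operator $\nu'$ satisfies $\operatorname{rk}\nu'^j\ge\operatorname{rk}\nu^j$ for all $j$.*

*Proof.* The tempered representations in question that have $U$-fixed vectors occur in finitely many families $\operatorname{Ind}(\delta\otimes\theta)$. Here $\delta$ is a discrete series of a Levi subgroup, and $\theta$ runs over all its unramified characters.

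Suppose that $\Pi$ is a subquotient of a member of such a family. The semisimplified parameter depends only on the cuspidal support [Mou]. So the parameter of $\delta\otimes\theta$ has the same semisimplification as $\varphi\oplus\mathrm{St}$.

Grade both by the absolute values of Frobenius. Each $\nu^j$ has maximal rank between graded pieces, so the rank inequalities force the same for $\nu'^j$. Thus the parameter of $\delta\otimes\theta$ is pure, and $\delta\otimes\theta$ is unitary. This makes $\Pi$ tempered, which is false.

It follows that the annihilator of each family in the Hecke algebra acts nontrivially on the simple module $\Pi^U$. The product of these ideals surjects onto $\operatorname{End}\Pi^U$. □

Let $\rho$ be a good lift and $\Xi$ an auxiliary set. Put $r=\rho\oplus\bigoplus_{\xi\in\Xi}\xi$, of dimension $2N$. Suppose that its weights are distinct at each embedding, and number the positive ones $1,\dots,N$ in increasing order. For a symplectic summand $r'$, let $\kappa(r')$ be $(-1)$ raised to the sum, over all embeddings, of the numbers given to its positive weights.

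PROPOSITION 11. *Suppose in addition that:*

1. *$\rho$ is automorphic, and $H^1_f(F,\rho\otimes\xi^\vee)=0$ for all $\xi\in\Xi$.*
2. *No finite place prime to $p$ is ramified both in $\rho$ and in some $\rho_j$.*
3. *At some $\mathfrak p\mid p$, $\rho$ and the $\rho_j$ are ordinary. Their weights there are independent of the embedding, lie outside $[-1,2]$, and differ pairwise by at least $2$. The largest belongs to $\rho$.*
4. *$4\mid N$, $\kappa(\rho)=-1$, and $\kappa(\rho_j)=w(\rho_j)$ for all $j$.*

*Then $w(\rho)=1$.*

*Proof.* Let $G$ be the special orthogonal group over $F$ of $E_8^{N/4}\perp\langle1\rangle$. It is compact at the real places and split at the finite places. We use the following form of Arthur's multiplicity formula for $G$ ([Ar], [Ta]).

The automorphic representations of $G$ lie in the packets of regular algebraic parameters $\psi=\boxplus\,\pi_i[d_i]$. Let $c_i$ be $-1$ on the $i$th summand and $1$ on the others. A member $\Pi$ of the packet is automorphic exactly when

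$$\prod_v\langle c_i,\Pi_v\rangle=\epsilon_\psi(c_i)\quad\text{for all }i.$$

The real places contribute $\kappa$ of the $i$th summand. If all $d_i$ equal $1$, then $\epsilon_\psi=1$. If $\psi=\pi_0\boxplus\dots\boxplus\pi_J\boxplus1[2]$, then $\epsilon_\psi(c_i)$ is the root number of $\pi_i$ for $0\le i\le J$, and these conditions imply the remaining one.

*Step 1: a nontempered form.* Suppose that $w(\rho)=-1$, and let $\psi$ be the parameter corresponding to $r$. At each finite place choose the member $\Pi_v$ of the associated Langlands packet with trivial character. It belongs to the Arthur packet, again with trivial character [Ar, Prop. 7.4.1]. By condition 4, $\Pi$ is automorphic.

At each finite $v\nmid p$ where $\rho$ ramifies, fix a level and an operator $f_v$ as in Lemma 10.

*Step 2: a family.* Let $h_1>\dots>h_N=1$ be the positive weights of $r$ at $\mathfrak p$. The spherical representation $\Pi_{\mathfrak p}$ is a summand of a representation induced from a unitary character of $\mathrm{GL}_1^{N-1}\times\mathrm{SO}_3$. The $N-1$ characters of $\mathrm{GL}_1$ may be permuted and inverted freely. So $\Pi_{\mathfrak p}$ has a refinement whose first $N-1$ Frobenius eigenvalues have slopes $h_1,\dots,h_{N-1}$. Here slopes are normalized so that $\chi$ has slope $1$.

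Use the eigenvariety of [Lo], overconvergent only at $\mathfrak p$, for the spherical Hecke operators, the $f_v$, and the Atkin-Lehner operators at $\mathfrak p$. Vary the weights at $\mathfrak p$ along the line $h_i(t)=h_i+(N+1-i)t$, and fix the others.

This eigenvariety is equidimensional and locally finite over the line. Its normalized slopes are locally constant, and its points of small slope relative to the weight are classical. We obtain a smooth affinoid curve $D$, a point $b_0$ giving $\Pi$, and classical $E$-points $b_m\to b_0$ whose integers $t_m$ tend to $+\infty$. The corresponding representations $\Pi_m$ are spherical at the other places above $p$, and no $f_v$ kills them.

For large $m$, no two weights of $\Pi_m$ at $\mathfrak p$ are consecutive. So its parameter $\psi_m$ has all $d_i=1$. Let $r_m$ be its Galois representation. It is pure and satisfies local-global compatibility [Car].

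At $\mathfrak p$ its Frobenius slopes differ pairwise by more than $1$. So it is crystalline there, as it is at the other places above $p$. Its first $N-1$ slopes are the $h_i(t_m)$. Weak admissibility then gives a filtration of $r_m|_{G_{\mathfrak p}}$. On inertia its successive pieces are

$$\chi^{h_1(t_m)},\dots,\chi^{h_{N-1}(t_m)},\quad\text{a plane},\quad\chi^{1-h_{N-1}(t_m)},\dots,\chi^{1-h_1(t_m)}.\tag{10}$$

*Step 3: the family splits.* The traces of the $r_m$ interpolate to a pseudocharacter on $D$. After passing to a finite cover and shrinking, it is a sum of traces of generically absolutely irreducible representations on free $\mathcal O(D)$-modules [BC, Ch. 7]. Consider the one whose fibre at $b_0$ has $\rho$ as a constituent.

Suppose that this fibre has another constituent. Since $r$ is multiplicity free, Ribet's lattice argument lets us change the lattice at $b_0$ so that the fibre has socle $\rho$. The fibre then contains a nonsplit extension $\mathcal E$ of some $\xi\in\Xi$ by $\rho$.

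By (C2), $\mathcal E$ is crystalline at the places above $p$ other than $\mathfrak p$. At $\mathfrak p$, the filtrations induced by (10) converge along a subsequence, by compactness of the flag variety. The limit of the middle piece has constituents among $1$ and $\chi$, and $\mathcal E$ contains at most one of these. Thus $\mathcal E|_{G_{\mathfrak p}}$ has a full flag whose weights decrease by at least $2$ at each step. It is crystalline by (C1).

Away from $p$ we have $H^1=H^1_f$ for $\rho\otimes\xi^\vee$. So $\mathcal E$ contradicts condition 1.

Hence $r_m=\rho^{(m)}\oplus r'_m$ with $\rho^{(m)}\to\rho$. The representation $\rho^{(m)}$ is self-dual because $\rho$ occurs only once in $r$, and it is symplectic because it lifts $V$.

After passing to a subsequence, it lies on the components of $\rho$ at the places above $p$ other than $\mathfrak p$, and is ordinary at $\mathfrak p$. Its weights occupy the same positions as those of $\rho$. So it is a good lift with $\kappa(\rho^{(m)})=-1$. By Proposition 8(c), it comes from a cuspidal representation $\pi^{(m)}$.

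*Step 4: the parameter splits.* Let $\pi'$ be the cuspidal summand of $\psi_m$ whose Galois representation contains $\rho^{(m)}$. We claim that $\pi'=\pi^{(m)}$. By [PT, Thm. 1.7], there is a coefficient prime at which the Galois representation $r'$ of $\pi'$ is irreducible. Let $\rho'$ be that of $\pi^{(m)}$ at the same prime, and let $\mathcal G$ be the Zariski closure of the image of $r'\oplus\rho'$.

The characteristic polynomials of $\rho'$ divide those of $r'$ on Frobenius elements, hence on $\mathcal G$. Choose a maximal torus containing a Hodge-Tate cocharacter for an embedding corresponding to $\mathfrak p$. Every character of this torus in $\rho'$ occurs in $r'$.

By condition 3, the unique character of $r'$ that is largest on this cocharacter also occurs in $\rho'$. It is extremal in both, so $r'$ and $\rho'$ share an irreducible $\mathcal G^0$-constituent. The restriction of $r'$ to $\mathcal G^0$ is multiplicity free, and $\mathcal G$ permutes its constituents transitively. Therefore $\dim r'\le\dim\rho'$, proving the claim.

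*Step 5: the contradiction.* Let $c$ be the element of the centralizer of $\psi_m$ attached to $\pi^{(m)}$. If $\rho^{(m)}$ or $r'_m$ has unramified Weil-Deligne representation at a finite place $v$, then $c$ is trivial in the local component group modulo the centre. In that case $\langle c,\Pi_{m,v}\rangle=1$. We check that this happens at every finite place when $m$ is large.

Above $p$ both summands are crystalline. If $v\nmid p$ and $\rho$ is unramified at $v$, then by purity it lies only on the unramified component. So $\rho^{(m)}$ is unramified there.

Suppose that $\rho$ ramifies at $v\nmid p$. The traces of $r'_m$ tend to unramified ones, so inertia acts unipotently on $r'_m$. By semicontinuity, the powers of the monodromy operator of $\rho^{(m)}$ have at least the ranks of those of $\rho$. If $r'_m$ had nonzero monodromy, $f_v$ would therefore kill the tempered representation $\Pi_{m,v}$. So $r'_m$ is unramified at $v$.

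The multiplicity formula for $\Pi_m$ now gives $\kappa(\rho^{(m)})=1$, a contradiction. □

## 9. The proof over number fields

PROPOSITION 12. *If $F$ is totally real and $V$ satisfies (∗), then $\Delta(\rho)=1$ for every good lift $\rho$.*

*Proof.* By Solomon's induction theorem, an odd multiple of the trivial character of a finite group is an integral combination of permutation characters induced from $2$-hyperelementary subgroups. Selmer ranks and global root numbers are inductive.

So, given a totally real Galois extension disjoint from $F(V,\zeta_p)$, it suffices to prove the result over the fixed fields of such subgroups. We use this twice.

First fix $v\mid p$. Choose a Galois extension $K/F_v$ of degree $b\ge2$ over which $V$ and $\omega$ are trivial and an admissible point on the component of $\rho_v$ acquires its flag. For large $l$, choose a totally real extension of $F$ of degree $l$, with local algebra $K\times F_v^{\,l-b}$ at $v$, whose Galois closure has group $S_l$ and is disjoint from $F(V,\zeta_p)$.

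Let $H\subset S_l$ be $2$-hyperelementary. Some set of size $b$ is not the support of an element of $H$. Otherwise commutators of elements whose supports meet in one point would give two disjoint $3$-cycles in $H$, whose Sylow $3$-subgroup is cyclic.

Thus at least $(l-b)!$ cosets of the decomposition group have trivial stabilizer in $H$. Since $\#H\le4^l$, they form at least two orbits. We may therefore assume that $F$ has two places $\mathfrak p,\mathfrak p'$ with completion $K$.

A second application, with Proposition 8(b) and solvable descent, lets us assume also that $\rho$ is automorphic.

At $\mathfrak p$ and $\mathfrak p'$, the component of $\rho$ contains a lift with a stable Lagrangian. Replace it by the component of a lift $Y\oplus Y^*$ having the same residual Lagrangian, chosen as follows.

- At $\mathfrak p$, take $Y=\bigoplus\chi^{h_i}$, with the $h_i$ large and far apart.
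- At $\mathfrak p'$, take $Y$ to be a sum of crystalline characters with trivial reduction. Their weights are to be divisible by $N\mathfrak p'-1$, with absolute values large and far apart.

A global lift on the new components exists by Proposition 8(a). It has the same $\Delta$, by (1), (8) and Lemmas 3 and 4.

Negating one weight of $Y$ at $\mathfrak p'$ changes $\gamma$, by (2). With all other components fixed, it therefore changes the parity of $h^1_f$, by (3), (7) and the same lemmas. So we may assume that $h^1_f(F,\rho)$ is even.

Choose $1\le J\le4$ with $4\mid n+J+1$. Let $S$ contain the places above $p$ and those ramified in $\rho$, and take $F^c$ split at $S$. Characters of $F^c$ whose inductions have determinant $\chi$ exist with prescribed weights and prescribed restrictions to inertia at finitely many places [BLGGT, Lemma A.2.5].

So there is an auxiliary set, unramified at the places of $S$ prime to $p$, for which $r$ has distinct weights and condition 3 of Proposition 11 holds. Moving the positive weight of $\rho_1$ past one weight of $\rho$, at one embedding above $\mathfrak p'$, changes $\kappa(\rho)$. We use this to arrange $\kappa(\rho)=-1$.

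Next consider a quadratic character that is odd at exactly one real place, and trivial at $S$, at the $\mathfrak l_i$ and at the ramified places of $\rho_j$. Twisting $\rho_j$ by it changes $w(\rho_j)$. So we can arrange all of condition 4.

Proposition 9 gives a lift $\rho'$ on the same components above $p$ with all the required Selmer groups zero. It is automorphic by Proposition 8(c). Proposition 11 gives $w(\rho')=1$, so $\Delta(\rho')=1$. Finally $\Delta(\rho)=\Delta(\rho')$, by (8) and Lemma 4. □

It remains to connect good lifts to flat local conditions. Let $K/\mathbf Q_p$ be unramified and $p\ge5$. An irreducible finite flat module is induced from a character of an unramified extension. On inertia, this character is a product of fundamental characters with exponents $0$ or $1$ [Ra]. There are two consequences.

(R1) For irreducible flat $V'$ and $V''$, the group $H^2(K,\operatorname{Hom}(V',V''))$ vanishes unless $V'$ is étale and $V''$ is multiplicative. Indeed, nonvanishing means $V''\cong V'\otimes\omega$.

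(R2) An absolutely irreducible $G_F$-module that is finite flat at an unramified place above $p$ remains irreducible over $F(\zeta_p)$. Otherwise it is isomorphic to its twist by some $\omega^j\ne1$, and we may take $2\le j\le p-3$. But that twist has all its exponents in $[2,p-2]$.

LEMMA 13. *Let $K/\mathbf Q_p$ be unramified, with $p\ge5$. Every finite flat symplectic module $V$ has an admissible lift $T$ with $[L_T,L^0]=\gamma(T)$.*

*Proof.* Suppose first that $V$ is irreducible. Then $V$ is induced from a character $\bar\psi$ of an unramified extension $K_2$. The pairing makes its induction to the subfield $K_1$ of index $2$ symplectic. By Shapiro's lemma we may compute the sign over $K_1$.

Choose a totally real field $F$ and a CM quadratic extension in which $p$ is inert, with completions $K_1$ and $K_2$. Choose algebraic characters $\Psi_0,\Psi_1$ of the CM field, crystalline at $p$, whose inductions have determinant $\chi$.

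The weights of $\Psi_0$ are to be the exponents of $\bar\psi$. Those of $\Psi_1$ are to be congruent to them modulo $p^{[K_2:\mathbf Q_p]}-1$, pairwise distinct, and outside $[-1,2]$. We also make $\operatorname{Ind}\Psi_0$ irreducible at some finite place prime to $p$.

An unramified character of $K_2^\times$ that is trivial on $K_1^\times$ is trivial. So both characters reduce to $\bar\psi$ at $p$. After twisting $\Psi_1$ by a Teichmüller lift, they are congruent globally.

Now $\Delta(\operatorname{Ind}\Psi_1)=1$ by (R2) and Proposition 12. Also $\Delta(\operatorname{Ind}\Psi_0)=1$ by Nekovář's parity theorem for Hilbert newforms of parallel weight two and trivial character with a supercuspidal place [Ne1, Thm. 1.4]. The latter lift has local condition $L^0$ and $\gamma=1$. So (8) proves the lemma in this case.

In general, choose a maximal stable isotropic flag with irreducible steps, beginning with a flag in the multiplicative part $X$ of $V$. Its middle quotient is an orthogonal sum of irreducible symplectic modules. Lift this quotient as above to a lattice $T'$ with distinct weights.

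Lift the steps of the flag to inductions of crystalline characters with distinct large weights. Arrange that the weights of each step exceed those of all later steps, and those of $T'$, by at least $2$. By (C1), any lift of $V$ with these graded pieces is admissible.

By (R1), $X^\perp/X$ has such a lift. To include $X$, we use a dimension count in the manner of [EG]. Let $R_1$ classify upper triangular lifts of $X$ with the chosen diagonal characters, up to unramified twists. It is formally smooth.

Consider the parabolic subgroup stabilizing $X$, and its normal subgroup $\operatorname{Sym}^2X\otimes\chi^{-1}$. By (R1), our data lift over $R_1$ to the quotient by this subgroup. Lifts to the parabolic itself are given by the solutions of an affine system $dc=o$. Here $C^0\to C^1\to C^2$ is a finite free complex computing the cohomology of the subgroup.

At the solution giving $V$, the solution scheme has dimension at least $\dim R_1+\operatorname{rk}C^1-\operatorname{rk}C^2$. Its special fibre has smaller dimension if the locus $h^2\ge j$ in $\operatorname{Spec}R_1/\varpi$ has codimension at least $j$ for every $j$.

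By duality, $h^2$ is the dimension of the space of invariant symmetric forms on $X\otimes\omega^{-1}$. It suffices to check the codimension on the regular subscheme where this module is unramified. That subscheme is a formal neighbourhood in a Borel subgroup $B$, parametrized by the image of Frobenius.

The group $B$ has finitely many orbits on symmetric forms. So the pairs consisting of an element of $B$ and a form fixed by it make up a variety of dimension $\dim B$. This proves the codimension bound. Hence there is a solution in characteristic zero, giving a lift $T$.

The sum of $T$ and $T'$, the latter with its pairing negated, has a stable Lagrangian. Lemmas 1 and 3 give

$$[L_T,L^0]\,[L_{T'},L^0]=\gamma(T)\gamma(T'),$$

and the factors for $T'$ cancel by the first case. □

*Proof of Theorem 6 in case 2.* We may assume $V\ne0$, so that $p\ge5$. By Lemma 5, we may induce to $F=k_0$ and then pass to $X^\perp/X$ for a maximal stable isotropic $X$. The result is an orthogonal sum of absolutely irreducible symplectic modules, finite flat above $p$. It suffices to treat one of them, which we again call $V$.

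The pro-$p$ Sylow subgroups of $G_F$ lie in $G_{\tilde k}$. Together with (R2), this shows that $V$ satisfies (∗). By Proposition 8(a), it has a lift $\rho$ on the components of the lifts given by Lemma 13.

Lemmas 2, 4 and 13 and formula (6) give $\prod_v\epsilon(V,L_{\rho_v})=w(\rho)$. By (7) and Proposition 12, $\delta(V)=\Delta(\rho)=1$. □

## 10. Examples

COROLLARY 14. *In Theorem 7, suppose that $\operatorname{ord}_p\deg\lambda=2$, and that $A$ has split totally toric reduction at every bad place. Then the $p$-deficient places are the archimedean places and the bad places.*

*Proof.* Here $X=0$ and $\dim V=2$. At a bad place, $\lambda$ lifts to an isogeny of degree $\sqrt{\deg\lambda}$ between the uniformizing split tori. The $p$-part of its kernel is a Lagrangian $\mu_p\subset V$.

By Hilbert's Theorem 90, all of $H^1(k_v,\mu_p)$ maps into the Kummer image. Since $h^1(k_v,\mu_p)-h^0(k_v,\mu_p)=1$, Lemma 1 gives the sign $-1$. The other places were treated in Section 5. □

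For instance, let $A/\mathbf Q$ be such a variety, with $p\ge7$. Suppose that $\mathrm{III}(A)$ is finite, and that $A(\mathbf Q)$ and $A^\vee(\mathbf Q)$ are finite of order prime to $p$. Then $p$ divides $\#\mathrm{III}(A)$ to an odd power exactly when the number of bad primes is even.

COROLLARY 15. *In Theorem 7, suppose that $k=\mathbf Q$ and that $\frac12\operatorname{ord}_p\deg\lambda$ is odd. Consider the squarefree integers $D$ that are local squares at $2$, at $p$ and at all bad primes. For one choice of sign, and all but finitely many such $D$ of that sign, the $p^\infty$-Selmer group of the quadratic twist $A^D$ is infinite or has nonsquare order.*

*Proof.* Let $\eta$ be the character of $\mathbf Q(\sqrt D)$. At a prime $\ell\mid D$ the twisted kernel has no cohomology. The local sign there is $\eta_\ell(-1)$ raised to the power $\frac12\operatorname{ord}_p\deg\lambda$. The other local signs do not change. So twisting changes the parity of $N_p$ exactly when $D<0$, and we choose the sign making $N_p$ odd.

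For all but finitely many $D$, neither $A^D$ nor its dual has rational $p$-torsion. If the Selmer group is also finite, then it equals $\mathrm{III}(A^D)(p)$ and $i(\lambda)=0$. Apply Theorem 7. □

## 11. An open question

*Question.* Does Theorem 7 hold at every prime, without its three hypotheses, for suitable local signs above $p$?

Hypotheses 2 and 3 are what the automorphy lifting theorems of Section 6 need. Hypothesis 1 supplies the local signs above $p$, the irreducibility (R2), and the lifts of Lemma 13.

If $\lambda$ is $p$ times a principal polarization, Lemma 2 identifies our signs away from $p$ with the local root numbers of $A$, and $i(\lambda)$ is the $p^\infty$-Selmer rank. A complete answer would therefore include a local formula for the parity of that rank at every prime.
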